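\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\numberwithin{equation}{section}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\p}{\partial}

\begin{document}
\title[Absolute continuity for higher order periodic operators]{Absolute continuity for higher order elliptic operators with periodic potentials in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the operator $P(D)+q$ on $\R^n$ has purely absolutely continuous spectrum for every real elliptic polynomial $P$ with nonsingular principal part and every smooth real periodic potential $q$. The order, the dimension, the period lattice and the size of $q$ are arbitrary. For Gevrey potentials it suffices that the complex characteristics be simple in one direction. For elliptic polynomials with rational coefficients no condition on the characteristics is needed, and $q$ may be any real periodic distribution of class $W^{-1/2,2n}$. The proof is based on conjugation by linear exponential weights and on algebraic bounds for the number of nearby lattice frequencies at which the conjugated symbol is small.
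\end{abstract}

\maketitle

\section{Introduction}
Let $P$ be a real polynomial of even degree $m\ge2$ on $\R^n$, $n\ge2$, and let $p$ be its homogeneous part of degree $m$. We always assume that $P$ is elliptic, with the sign chosen so that
$$
p(\xi)>0,\quad \xi\in\R^n\setminus\{0\}.
$$
Then $P(D)$, where $D_j=-i\p_{x_j}$, is self-adjoint and bounded below on $L^2(\R^n)$, with form domain $H^{m/2}(\R^n)$.
\medskip

Let $q$ be a real potential on the torus $\T^n=\R^n/2\pi\Z^n$, regarded also as a periodic potential on $\R^n$. Any other period lattice is reduced to this one by a linear change of variables. The widest class that we consider is the Bessel potential space $W^{-1/2,2n}(\T^n)$, which contains $L^n(\T^n)$. By Appendix~\ref{appendix a}, the form $b_q(u,w)=\langle q,u\overline w\rangle$ is bounded on $H^{1/2}(\R^n)$. Hence the form sum
$$
\mathcal L_q=P(D)+q
$$
is a self-adjoint operator on $L^2(\R^n)$.
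\medskip

The problem is to decide whether the spectrum of $\mathcal L_q$ is purely absolutely continuous, or whether a spectral band can collapse to an eigenvalue. Conjugation by $e^{ik\cdot x}$, $k\in\C^n$, gives the operators
$$
\mathcal L_q(k)=P(D+k)+q:H^{m/2}(\T^n)\to H^{-m/2}(\T^n).
$$
The spectrum is purely absolutely continuous as soon as, for each $\lambda\in\R$, at least one of the operators $\mathcal L_{q-\lambda}(k)$ is injective; see Appendix~\ref{appendix b}.
\medskip

For $m=2$ the problem was solved by Thomas \cite{Th}. His theorem was extended to all dimensions in \cite{ReS}, and to $q\in L^{n/2}$, $n\ge3$, by Shen \cite{Sh}. Magnetic potentials were treated by Birman and Suslina \cite{BS} and by Sobolev \cite{So}; see also \cite{KL2,Da}. For second order operators with smooth variable leading coefficients, absolute continuity is the subject of \cite[Conjecture~6.13]{Ku2}. It holds under a reflection symmetry \cite{Fr} and, by recent work of Fu and Huang \cite{FH}, for generic coefficients. It can fail for H\"older continuous coefficients \cite{Fi}.
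\medskip

At higher order there can be no such general statement, because a periodic elliptic operator of order four may have eigenvalues; see \cite{Ku1} and the discussion in \cite{KL1}. This leaves the question of whether Thomas's theorem itself, with constant coefficients and a periodic potential, holds at every order. His proof rests on finding quasimomenta $k$ with
\begin{equation}\label{thomas}
\inf_{N\in\Z^n}|P(N+k)|\to\infty .
\end{equation}
For a quadratic symbol this is possible because $\Im P(N+k)$ is an affine function of $N$, and the same choice of $k$ serves for $(-\Delta)^l$. A general symbol has no such structure. Average the number of $N$ with $|P(N+k)|\le\Lambda$ over $\Re k\in[0,1)^n$ and $|\Im k|\le\tau$. For a typical $P$ and $n>m$ the result is of order $\tau^{n-2m}$. Thus counting gives \eqref{thomas} when $n<2m$, but in high dimensions the mean number of these resonant frequencies tends to infinity. To our knowledge, the question has been open for general symbols, even when $q$ is a trigonometric polynomial.
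\medskip

In this paper we answer it, with no relation between $n$ and $m$, for all symbols whose principal part is \emph{nonsingular}, that is,
\begin{equation}\label{nonsingular}
\nabla p(\zeta)\ne0\quad\text{for all }\zeta\in\C^n\setminus\{0\}.
\end{equation}
We also treat the weaker condition that, for some unit vector $\omega\in\R^n$,
\begin{equation}\label{direction}
\nabla p(\xi+i\omega)\neq0\quad\text{for all }\xi\in\R^n.
\end{equation}

\begin{Theorem}\label{main th}
Let $P$ be a real elliptic polynomial of degree $m\ge2$ on $\R^n$, $n\ge2$, and let $q$ be real and periodic. The spectrum of $P(D)+q$ is purely absolutely continuous in each of the following cases.
\begin{itemize}
\item[(i)] Condition \eqref{nonsingular} holds and $q\in C^r(\T^n)$, where $r$ is a finite number depending only on $n$ and $m$.
\item[(ii)] Condition \eqref{direction} holds and $q$ belongs to a Gevrey class, that is, its Fourier coefficients satisfy $|\widehat q(M)|\le Ce^{-|M|^\sigma}$ for some $0<\sigma\le1$.
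\end{itemize}
\end{Theorem}

Both conditions are invariant under real linear changes of variables, so the theorem holds for every lattice. Condition \eqref{nonsingular} only requires that the discriminant of $p$ be nonzero. It holds automatically when $m=2$. Condition \eqref{direction} holds whenever the variety $\{\nabla p=0\}\subset\C^n$ has complex dimension less than $n/2$, since the imaginary parts of its points then form a null set. It also follows from Calder\'on's condition in the Cauchy problem, namely that $z\mapsto p(\xi+z\omega)$ has simple roots for all real $\xi$ not parallel to $\omega$.
\medskip

Our second result puts no restriction on the complex characteristics and allows distributional potentials. Its hypothesis is arithmetic.

\begin{Theorem}\label{rational th}
Let $P$ be an elliptic polynomial of degree $m\ge2$ on $\R^n$, $n\ge2$, with rational coefficients. Then the spectrum of $P(D)+q$ is purely absolutely continuous for every real $q\in W^{-1/2,2n}(\T^n)$.
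\end{Theorem}

\begin{Corollary}\label{generic cor}
Among the real elliptic polynomials of degree $m$ there is a dense $G_\delta$ set of $P$ such that $P(D)+q$ has purely absolutely continuous spectrum for all real $q\in L^\infty(\T^n)$.
\end{Corollary}

Two cases are not settled here. We do not cover every irrational symbol that violates \eqref{direction} in all directions. We also do not know whether Theorem~\ref{main th} holds for all bounded potentials. The value of $r$ that we obtain, given in \eqref{r}, is very large.
\medskip

The proof of Theorem~\ref{main th} does not use \eqref{thomas}. Its main point is that resonant frequencies, however many there are in total, cannot gather in large groups. In case (i) we choose $\Im k$, of size $\tau$, so that each ball of radius $\tau^\delta$ contains a bounded number of them. The reason is that any large set of lattice points carries a real linear functional which turns the translates of $P$ into a nonconstant affine function of $k$. This functional comes from Macaulay's theorem on the Jacobian ideal of $p$, and it replaces the affine structure used by Thomas. In case (ii) we show by polynomial interpolation that the resonant frequencies form clusters whose isolation exceeds any fixed power of their size.
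\medskip

The remaining steps adapt known methods. Estimating the inverse of a finite matrix with few resonant sites by complex analysis, and then combining the local estimates, is standard in multiscale analysis; see Bourgain \cite{Bo}. Decompositions into resonant clusters at real quasimomenta are central to work on the Bethe--Sommerfeld conjecture, for example \cite{PS}. Selecting a complex frequency by averaging is familiar from the work of Haberman and Tataru \cite{HT} on Calder\'on's problem. Potentials of negative order are handled through the product theorem for Sobolev spaces \cite{RS}, as in Brown and Torres \cite{BrT} and Assylbekov \cite{As}.
\medskip

The paper is organized as follows. In Section~\ref{estimates} we count resonant frequencies and estimate the inverses of finite sections of $\mathcal L_q(k)$. Section~\ref{proof main} contains the proof of Theorem~\ref{main th}, and Section~\ref{proof rational} contains the proofs of Theorem~\ref{rational th} and Corollary~\ref{generic cor}. Appendix~\ref{appendix a} deals with the form $b_q$, and Appendix~\ref{appendix b} with the reduction to the torus.

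\section{Resonant frequencies and estimates for the conjugated operator}\label{estimates}
In this section and the next, $P$ and $q$ are as in Theorem~\ref{main th}, and $\tau$ is a sufficiently large parameter. Positive constants $c$ and $C$ may depend on $P$, $q$ and $\omega$, but not on $\tau$ or on points of $\C^n$.

We write $\mathcal P_j$ for the space of polynomials of degree at most $j$, and $B_\rho$ for the set $\{M\in\Z^n:|M|\le\rho\}$. Set
$$
s=n(m-2)+1,\quad \nu=\dim\mathcal P_{s-1},\quad \delta=\frac1{4(n+s)(\nu+1)},\quad R=\tau^\delta,
$$
and
$$
v=1+\sum_{M\in\Z^n}|\widehat q(M)|.
$$
For $\zeta\in\C^n$, consider the finite matrix
$$
H_\rho(\zeta)=\big(P(\zeta+M)\delta_{MM'}+\widehat q(M-M')\big)_{M,M'\in B_\rho}.
$$
When $\zeta=N+k$, this is the section of $\mathcal L_q(k)$ on the frequencies $N+B_\rho$. All matrix norms are operator norms on $\ell^\infty$. In particular, every submatrix of $(\widehat q(M-M'))$ has norm at most $v-1$.
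\medskip

We begin with case (i). We need Macaulay's theorem; see \cite[Section~6.2]{Vo}. Under \eqref{nonsingular} the derivatives $\p_1p,\dots,\p_np$ form a regular sequence, and the quotient of $\C[x]$ by the ideal that they generate has Hilbert series $(1+t+\dots+t^{m-2})^n$. This polynomial has degree $s-1$. Hence every monomial of degree $s$ can be written as
\begin{equation}\label{macaulay}
x^\alpha=\sum_{j=1}^n a_{\alpha j}(x)\,\p_jp(x),\quad |\alpha|=s,
\end{equation}
with $a_{\alpha j}$ homogeneous of degree $s-m+1$. Since $p$ is real, we may take the $a_{\alpha j}$ real.

\begin{Proposition}\label{functional}
Assume \eqref{nonsingular}, and let $S\subset B_R$ have $\nu+1$ elements. There is a functional $\ell(f)=\sum_{M\in S}\ell_Mf(M)$ with real coefficients such that
$$
\ell=0\text{ on }\mathcal P_{m-2},\qquad |\ell(\nabla p)|\ge\frac1n,\qquad \sum_{M\in S}|\ell_M|\le C\tau^{1/4}.
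$$
\end{Proposition}
\begin{proof}
Let $W_j\subset\R^S$ consist of the restrictions to $S$ of the real polynomials in $\mathcal P_j$. We claim that $W_s\ne W_{s-1}$. Otherwise $W_{s-1}$ would be invariant under multiplication by the coordinates. As it contains the constants, it would contain the restrictions of all polynomials, and so would equal $\R^S$. This is impossible, because $\dim W_{s-1}\le\nu$.

The annihilator of $W_{s-1}$ is the kernel of a $\nu\times(\nu+1)$ integer matrix whose entries are bounded by $R^{s-1}$. By Cramer's rule it is spanned by integer vectors with entries bounded by $\nu!R^{(s-1)\nu}$. One of these vectors, say $(\beta_M)$, does not annihilate $W_s$. Thus $\sum\beta_MM^\alpha$ is a nonzero integer for some $\alpha$ with $|\alpha|=s$. By \eqref{macaulay}, there is $j$ such that
$$
\Big|\sum_{M\in S}\beta_M\,a_{\alpha j}(M)\,\p_jp(M)\Big|\ge\frac1n.
$$
Put $\ell_M=\beta_Ma_{\alpha j}(M)$. If $f\in\mathcal P_{m-2}$, then $a_{\alpha j}f\in\mathcal P_{s-1}$, and so $\ell(f)=0$. Finally, $\sum|\ell_M|\le CR^{s(\nu+1)}\le C\tau^{1/4}$.
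\end{proof}

Because $\ell$ is real, it leads to a condition on the imaginary part of the quasimomentum alone. We can therefore impose this condition on all translates of $S$ at once.

\begin{Proposition}\label{few}
Assume \eqref{nonsingular}. There is $\eta\in\R^n$, $|\eta|=\tau$, such that every $\zeta\in\C^n$ with $|\Im\zeta-\eta|\le1$ satisfies
$$
\#\{M\in B_R:|P(\zeta+M)|\le 8(\nu+2)v\}\le\nu.
$$
\end{Proposition}
\begin{proof}
For each $S\subset B_R$ with $\nu+1$ elements, take $\ell=\ell_S$ from Proposition~\ref{functional} and put $b_S=\ell_S(\nabla p)\in\R^n$. There are at most $(3R)^{n(\nu+1)}\le C\tau^{1/4}$ such sets. For each of them, the inequality $|\eta\cdot b_S|<\tau^{1/2}|b_S|$ holds on a proportion at most $C\tau^{-1/2}$ of the sphere $|\eta|=\tau$. Choose $\eta$ for which all these inequalities fail. Then
\begin{equation}\label{large}
|\Im\zeta\cdot b_S|\ge(\tau^{1/2}-1)/n\quad\text{whenever }|\Im\zeta-\eta|\le1.
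\end{equation}

The polynomial $x\mapsto P(\zeta+x)-P(x)-\zeta\cdot\nabla p(x)$ has degree at most $m-2$. Hence
$$
\ell_S(P(\zeta+\cdot))=\ell_S(P)+\zeta\cdot b_S,
$$
where $\ell_S(P)$ is real. If $|P(\zeta+M)|\le8(\nu+2)v$ for all $M\in S$, then taking imaginary parts gives $|\Im\zeta\cdot b_S|\le C\tau^{1/4}$. This contradicts \eqref{large}.
\end{proof}

In case (ii) we use the following substitute, which holds for every real elliptic $P$. Here the constants may also depend on $b$.

\begin{Proposition}\label{isolated}
Let $b\ge1$ be a fixed integer. For every $\zeta\in\C^n$ there is an integer $\Lambda$, with $\log\tau\le\Lambda\le(\log\tau)^C$, that has the following property. If $M\in\Z^n$ satisfies
$$
|M|\le\Lambda^{3b}\quad\text{and}\quad|P(\zeta+M)|\le\Lambda,
$$
then
\begin{equation}\label{cluster}
|M|\le\Lambda/3\quad\text{and}\quad\Re P(\zeta+M)\ge-\Lambda/100.
\end{equation}
\end{Proposition}
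\begin{proof}
Put $J=\dim\mathcal P_{m-1}$ and $A=m^2(J+1)+1$. Define $\Lambda_0=\lceil\log\tau\rceil$ and $\Lambda_{j+1}=\Lambda_j^{3bA}$, and let
$$
S_j=\{M\in\Z^n:|M|\le\Lambda_j^{3b},\ |P(\zeta+M)|\le\Lambda_j\}.
$$
Let $V_j\subset\R^J$ be the span of the integer vectors $X(M)=(M^\alpha)_{|\alpha|\le m-1}$, $M\in S_j$. These spaces increase with $j$, so $V_j=V_{j+1}$ for some $j\le J$. Fix this $j$, and put $\rho=\Lambda_j^{3b}$ and $\Lambda=\Lambda_{j+1}=\rho^A$. We must prove \eqref{cluster} for $M\in S_{j+1}$.

Choose points $M_i\in S_j$ such that the vectors $X(M_i)$ form a basis of $V_j$. Since a nonzero integer minor has modulus at least one, Cramer's rule gives
$$
X(M)=\sum_i\beta_iX(M_i),\qquad|\beta_i|\le C\rho^{(m-1)J}(1+|M|)^{m-1}.
$$
The polynomial $f=P(\zeta+\cdot)-p$ belongs to $\mathcal P_{m-1}$, so $f(M)=\sum\beta_if(M_i)$. Moreover, $|f(M_i)|\le\Lambda_j+C\rho^m\le C\rho^m$. It follows that
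$$
|P(\zeta+M)-p(M)|\le C\rho^{m(J+1)}(1+|M|)^{m-1}.
$$
By ellipticity and Young's inequality,
$$
\Re P(\zeta+M)\ge c|M|^m-C\rho^{m^2(J+1)}\ge c|M|^m-\Lambda/100.
$$
This proves the second inequality in \eqref{cluster}. The left-hand side is at most $\Lambda$, so we also get $|M|\le C\Lambda^{1/m}\le\Lambda/3$.
\end{proof}

From now on, $\eta$ is the vector from Proposition~\ref{few} in case (i), and $\eta=\tau\omega$ in case (ii). We call a point $\zeta\in\C^n$ \emph{regular} if $|\Im\zeta-\eta|\le1$ and
$$
\det H_\rho(\zeta+ze_l)\ne0
$$
for all integers $1\le\rho\le R$, all coordinate vectors $e_l$, and all complex $z$ with $|z|\le\tau^{-n}$.

\begin{Proposition}\label{choice of k}
There is $k\in\C^n$ such that $N+k$ is regular for every $N\in\Z^n$ with $|P(N+k)|\le v$.
\end{Proposition}
\begin{proof}
By ellipticity there is $C_0$ such that every $\zeta$ with $|\Im\zeta-\eta|\le1$ and $|P(\zeta)|\le v$ lies in
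$$
U=\{\zeta\in\C^n:|\Re\zeta|\le C_0\tau,\ |\Im\zeta-\eta|\le1\}.
$$
Let $E$ be the compact set of points of $U$ that are not regular.

Fix $\rho$, $l$ and all coordinates of $\zeta$ except $\zeta_l$. Then $\det H_\rho(\zeta)$ is a polynomial in $\zeta_l$ of degree $m\#B_\rho\le CR^n$, with leading coefficient $p(e_l)^{\#B_\rho}\neq0$. The points within distance $\tau^{-n}$ of its roots form a set of area at most $CR^n\tau^{-2n}$. For $\zeta\in U$, the other coordinates range over a set of volume at most $C\tau^{n-1}$. Summing over $\rho$ and $l$, we obtain
$$
|E|\le CR^{n+1}\tau^{-n-1}\le C\tau^{-n}.
$$

Let $K=\{k\in\C^n:\Re k\in[0,1)^n,\ |\Im k-\eta|\le1\}$. The translates $N+K$ are disjoint. Hence the set of $k\in K$ such that $N+k\in E$ for some $N$ has measure at most $|E|$. Since $|K|$ is positive and independent of $\tau$, this set is not all of $K$.
\end{proof}

Our next task is to bound $H_\rho(\zeta)^{-1}$ at regular points. In both cases we have
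\begin{equation}\label{gradient}
|\nabla p(\zeta)|\ge c|\zeta|^{m-1}\quad\text{when }|\Im\zeta-\eta|\le1.
\end{equation}
In case (i) this follows from homogeneity. In case (ii), the closure of the set of vectors $(\xi+i\omega)/|\xi+i\omega|$ is obtained by adding the real unit vectors, at which $\nabla p\ne0$ by Euler's identity. This gives \eqref{gradient} for $\Im\zeta=\eta$. A displacement of length at most one changes $\nabla p$ only by $\mathcal O(|\zeta|^{m-2})$, so \eqref{gradient} follows.

Given a regular point $\zeta$, choose $l$ so that $a=\p_lp(\zeta)$ satisfies $|a|\ge c|\zeta|^{m-1}$. For $y\in\C^n$ with $|y|\le R+1$ we have $|\p_lP(\zeta+y)-a|\le CR|\zeta|^{m-2}$. Since $|\zeta|\ge\tau-1$, integration gives
\begin{equation}\label{parallel}
|P(\zeta+M+ze_l)-P(\zeta+M)-az|\le CR\tau^{-1}|az|,\quad M\in B_R,\quad |z|\le1.
\end{equation}
Thus all diagonal entries of $H_\rho(\zeta+ze_l)$ move with almost the same large velocity $a$.

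\begin{Proposition}\label{inverse i}
In case (i), for every regular $\zeta$ and every integer $1\le\rho\le R$,
$$
\|H_\rho(\zeta)^{-1}\|\le(2\tau^n)^\nu.
$$
\end{Proposition}
\begin{proof}
The intervals $(8jv-4v,8jv+4v)$, $1\le j\le\nu+1$, are disjoint. By Proposition~\ref{few}, one of them contains none of the numbers $|P(\zeta+M)|$, $M\in B_\rho$. Fix this $j$ and put $t=8jv/|a|\le1$.

On the circle $|z|=t$ we have $|P(\zeta+M)+az|\ge4v$, while the right-hand side of \eqref{parallel} is at most $v$. Hence $|P(\zeta+M+ze_l)|\ge3v$ on this circle. By Rouch\'e's theorem, $P(\zeta+M+ze_l)$ has one zero in $|z|<t$ if $|P(\zeta+M)|<8jv$, and no zero otherwise. The product of these functions over $M\in B_\rho$ therefore has at most $\nu$ zeros in the disc.

On the circle, $H_\rho(\zeta+ze_l)$ has an inverse of norm at most one. This remains true if $q$ is multiplied by any number in $[0,1]$. By the argument principle, $\det H_\rho(\zeta+ze_l)$ has as many zeros in the disc as it has for $q=0$. Denote these zeros, repeated according to multiplicity, by $z_1,\dots,z_\mu$. Then $\mu\le\nu$, and $|z_i|>\tau^{-n}$ because $\zeta$ is regular.

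By Cramer's rule, the matrix function
$$
(z-z_1)\cdots(z-z_\mu)\,H_\rho(\zeta+ze_l)^{-1}
$$
is holomorphic in the closed disc. Its norm on the circle is at most $2^\mu$. The maximum principle at $z=0$ gives the claim.
\end{proof}

\begin{Proposition}\label{inverse ii}
In case (ii), let $\zeta$ be regular with $|P(\zeta)|\le v$, and let $\Lambda$ be as in Proposition~\ref{isolated}. Then for every integer $1\le\rho\le\Lambda^{3b}$,
$$
\|H_\rho(\zeta)^{-1}\|\le\exp(\Lambda^{n+2}).
$$
\end{Proposition}
\begin{proof}
Since $\Lambda\le(\log\tau)^C$, we have $\rho\le R$ and $\Lambda\le|a|$. Put $z=\Lambda w/(2a)$, where $|w|\le1$, and $d_M(w)=P(\zeta+M+ze_l)$. By \eqref{parallel},
$$
|d_M(w)-P(\zeta+M)-\Lambda w/2|\le1,\quad M\in B_\rho.
$$
Let $S=\{M\in B_\rho:|P(\zeta+M)|\le\Lambda\}$ and $\mu=\#S$. This set contains $0$, and $\mu\le\Lambda^n$ by \eqref{cluster}.

For $M\in B_\rho\setminus S$ we have $|d_M(w)|\ge\Lambda/2-1\ge2v^2$. So the block of $H_\rho(\zeta+ze_l)$ on $B_\rho\setminus S$ has an inverse of norm at most $v^{-2}$. The Schur complement $\Sigma(w)$ of this block is a holomorphic $\mu\times\mu$ matrix function, and
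$$
\|\Sigma(w)-\operatorname{diag}(d_M(w))_{M\in S}\|\le v.
$$
In particular $\|\Sigma(w)\|\le2\Lambda$. By \eqref{cluster}, we have $\Re d_M(1/2)\ge\Lambda/4-\Lambda/100-1$ for $M\in S$. Hence all eigenvalues of $\Sigma(1/2)$ have modulus at least $\Lambda/5$. The function $F(w)=\det(\Sigma(w)/(2\Lambda))$ thus satisfies
$$
|F|\le1,\qquad|F(1/2)|\ge10^{-\mu}.
$$
It has no zeros in $|w|\le\tau^{-n}$, because $\zeta$ is regular and $|z|\le|w|$.

Let $w_i$ be the zeros of $F$ in the unit disc. By the Blaschke factorization,
$$
-\log|F(w)|=g(w)+\sum_iG(w,w_i),\qquad G(w,w')=\log\Big|\frac{1-\overline{w'}w}{w-w'}\Big|,
$$
where $g\ge0$ is harmonic. Harnack's inequality gives $g(0)\le3g(1/2)$, and also $G(0,w_i)\le5G(1/2,w_i)$ when $|w_i|\ge3/4$. For the other zeros we have $G(0,w_i)\le n\log\tau$ and $G(1/2,w_i)\ge c$. Consequently
$$
-\log|F(0)|\le C\log\tau\,\big(-\log|F(1/2)|\big)\le C\mu\log\tau\le C\Lambda^{n+1}.
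$$
Every minor of $\Sigma(0)/(2\Lambda)$ has modulus at most one, so $\|\Sigma(0)^{-1}\|\le\mu/|F(0)|$. The block inversion formula gives $\|H_\rho(\zeta)^{-1}\|\le C(1+\|\Sigma(0)^{-1}\|)$, and the estimate follows.
\end{proof}

\section{Proof of Theorem~\ref{main th}}\label{proof main}
The first step is to show that an element of the kernel of $\mathcal L_q(k)$ can be cut off, with a small error, in any shell that contains no resonant frequencies. Put
$$
\theta(h)=\sum_{|M|>h}|\widehat q(M)|.
$$

\begin{Proposition}\label{cutoff}
Suppose that $\mathcal L_q(k)$ is not injective. Then there is $N\in\Z^n$ such that $\zeta=N+k$ satisfies $|P(\zeta)|\le v$ and has the following property. Let $\rho,h$ be positive integers such that $H_\rho(\zeta)$ is invertible and
\begin{equation}\label{shell}
|P(\zeta+M)|\ge2v\quad\text{for all }M\in\Z^n\text{ with }\big||M|-\rho\big|\le2h^2.
\end{equation}
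Then
\begin{equation}\label{lower}
1\le2v\,\big(2^{-h}+\theta(h)\big)\,\|H_\rho(\zeta)^{-1}\|.
\end{equation}
\end{Proposition}
\begin{proof}
Let $u\ne0$ be in the kernel. Its Fourier coefficients tend to zero, so $|\widehat u|$ attains its maximum at some $N$. Put $u_M=\widehat u(N+M)/\widehat u(N)$. Then $u_0=1$, $|u_M|\le1$, and
\begin{equation}\label{fourier}
P(\zeta+M)u_M=-\sum_{M'}\widehat q(M-M')u_{M'},\quad M\in\Z^n.
\end{equation}
Taking $M=0$ gives $|P(\zeta)|\le v$.

Let $U_j$ be the maximum of $|u_M|$ over $\big||M|-\rho\big|\le jh$. Split the sum in \eqref{fourier} according to whether $|M-M'|\le h$ or not. By \eqref{shell}, we get
$$
2vU_j\le vU_{j+1}+\theta(h),\quad1\le j\le h.
$$
Since $U_{h+1}\le1$ and $v\ge1$, iteration yields $U_1\le2^{-h}+\theta(h)$.

Now let $u'=(u_M)_{M\in B_\rho}$. By \eqref{fourier},
$$
(H_\rho(\zeta)u')_M=-\sum_{|M'|>\rho}\widehat q(M-M')u_{M'},\quad M\in B_\rho.
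$$
In each term, either $|M'|\le\rho+h$, so that $|u_{M'}|\le U_1$, or else $|M-M'|>h$. Therefore
$$
\|H_\rho(\zeta)u'\|_{\ell^\infty}\le vU_1+\theta(h)\le2v\big(2^{-h}+\theta(h)\big).
$$
Since $\|u'\|_{\ell^\infty}=1$, this proves \eqref{lower}.
\end{proof}

We turn to the theorem. Its hypotheses are unchanged when $q$ is replaced by $q-\lambda$. By Proposition~\ref{criterion}, it is therefore enough to find one $k$ for which $\mathcal L_q(k)$ is injective.

Take $\tau$ large and $k$ as in Proposition~\ref{choice of k}. Suppose that $\mathcal L_q(k)$ is not injective, and let $\zeta=N+k$ be given by Proposition~\ref{cutoff}. Since $|P(\zeta)|\le v$, the point $\zeta$ is regular.
\medskip

In case (i), put $h=\lfloor R^{1/3}\rfloor$. The shells
$$
\{M\in\Z^n:\big||M|-5jh^2\big|\le2h^2\},\quad1\le j\le\nu+1,
$$
are disjoint and lie in $B_R$. By Proposition~\ref{few}, condition \eqref{shell} holds for one of the radii $\rho=5jh^2$. Fix an integer $r$ with
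\begin{equation}\label{r}
r>n+3n\nu/\delta.
\end{equation}
If $q\in C^r(\T^n)$, then $|\widehat q(M)|\le C(1+|M|)^{-r}$, and so $\theta(h)\le Ch^{n-r}$. Combining \eqref{lower} with Proposition~\ref{inverse i}, we obtain
$$
1\le C\tau^{\,n\nu-\delta(r-n)/3}.
$$
The exponent is negative by \eqref{r}, so this is false for large $\tau$.
\medskip

In case (ii), fix an integer $b$ with $b\sigma\ge n+3$, and take $\Lambda$ from Proposition~\ref{isolated}. Put $h=\Lambda^b$ and $\rho=5h^2$. Every point $M$ of the shell in \eqref{shell} satisfies $\Lambda/3<|M|\le\Lambda^{3b}$. By Proposition~\ref{isolated}, $|P(\zeta+M)|>\Lambda\ge2v$ at these points, so \eqref{shell} holds. The Gevrey condition gives $2^{-h}+\theta(h)\le C\exp(-h^\sigma/2)$. Combining \eqref{lower} with Proposition~\ref{inverse ii}, we obtain
$$
1\le C\exp\big(\Lambda^{n+2}-\Lambda^{n+3}/2\big).
$$
Since $\Lambda\ge\log\tau$, this too is false for large $\tau$.

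In both cases $\mathcal L_q(k)$ is injective, and Theorem~\ref{main th} is proved.

\section{Proof of Theorem~\ref{rational th}}\label{proof rational}
For rational symbols, a congruence removes all resonant frequencies at certain special quasimomenta.

\begin{Proposition}\label{gap}
Let $P$ be elliptic of degree $m\ge2$ with rational coefficients. There are $\kappa\in\R$, $c>0$ and arbitrarily large $\tau$ such that $k=(\kappa+i\tau)e_1$ satisfies
$$
|P(N+k)|\ge c(\tau+1+|N|),\quad N\in\Z^n.
$$
\end{Proposition}
\begin{proof}
After multiplying $P$ by a positive integer, we may assume that its coefficients are integers. Choose a prime $d$ that does not divide the nonzero integer $mp(e_1)$. Let $\kappa=1/d$, and let $\tau$ be a positive multiple of $d^m$. With $\xi=N+e_1/d$, Taylor's formula gives
$$
\frac{\Im P(N+k)}\tau=\p_1P(\xi)+\sum_{j\ge3,\ j\text{ odd}}(-1)^{(j-1)/2}\,\tau^{j-1}\frac{\p_1^jP(\xi)}{j!}.
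$$
The polynomials $\p_1^jP/j!$ have integer coefficients and $d\xi\in\Z^n$, so every term of the sum is an integer. On the other hand, $d\xi\equiv e_1\pmod d$. Hence $d^{m-1}\p_1P(\xi)$ is an integer congruent to $\p_1p(e_1)=mp(e_1)$ modulo $d$. As $m\ge2$, it follows that $\p_1P(\xi)\in d^{1-m}\Z\setminus\Z$. Therefore
$$
|\Im P(N+k)|\ge d^{1-m}\tau,\quad N\in\Z^n.
$$
This proves the estimate for $|N|\le C_0\tau$, for any fixed $C_0$. If $C_0$ is large enough, ellipticity gives $|P(N+k)|\ge c|N|^m$ for the remaining $N$.
\end{proof}

Let $q\in W^{-1/2,2n}(\T^n)$ be real, let $\lambda\in\R$, and take $k$ from Proposition~\ref{gap}. Suppose that $\mathcal L_{q-\lambda}(k)u=0$ with $u\in H^{m/2}(\T^n)$. Define $w$ by
$$
\widehat w(N)=\frac{P(N+k)}{|P(N+k)|}\,\widehat u(N),
$$
so that $u$ and $w$ have the same $L^2$-based Sobolev norms. Testing the equation against $w$ and using Proposition~\ref{form bound}, we find, for any $\varepsilon>0$,
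\begin{align*}
c\tau\|u\|_{L^2}^2+c\|u\|_{H^{1/2}}^2&\le\sum_N|P(N+k)||\widehat u(N)|^2\\
&\le\varepsilon\|u\|_{H^{1/2}}^2+(C_\varepsilon+|\lambda|)\|u\|_{L^2}^2.
\end{align*}
Take $\varepsilon=c$ and then $\tau$ large. We conclude that $u=0$, and Theorem~\ref{rational th} follows from Proposition~\ref{criterion}.
\medskip

To prove Corollary~\ref{generic cor}, let $\mathcal U_j$ be the set of real elliptic $P$ of degree $m$ such that $\inf_N|P(N+k)|>j$ for some $k\in\C^n$. This set is open. Indeed, for fixed $k$ we have $|P(N+k)|\to\infty$ as $|N|\to\infty$, locally uniformly in $P$, so only finitely many $N$ matter. It is dense by Proposition~\ref{gap}. By Baire's theorem, $\bigcap_{j\ge1}\mathcal U_j$ is a dense $G_\delta$ set.

Let $P$ belong to this set, let $q$ be real and bounded, and let $\lambda\in\R$. Choose $j>\|q-\lambda\|_{L^\infty}$ and a corresponding $k$. Then $\mathcal L_{q-\lambda}(k)$ is injective by Parseval's identity, and Proposition~\ref{criterion} applies.

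\appendix
\section{Mapping properties of $b_q$}\label{appendix a}
We use the following case of the product theorem \cite[Subsection~4.4.4, Theorem~2]{RS}. For $n\ge2$,
\begin{equation}\label{product}
\|uw\|_{W^{1/2,\,2n/(2n-1)}(\R^n)}\le C\|u\|_{H^{1/2}(\R^n)}\|w\|_{H^{1/2}(\R^n)}.
\end{equation}
The space on the left is dual to $W^{-1/2,2n}(\R^n)$. The argument below is a periodic version of the duality argument in \cite[Appendix~A]{As}.

Fix a real $\chi\in C_0^\infty(\R^n)$ whose translates $\chi_\gamma=\chi(\cdot-\gamma)$, $\gamma\in2\pi\Z^n$, satisfy $\sum_\gamma\chi_\gamma^2=1$. Fix also $\widetilde\chi\in C_0^\infty(\R^n)$ equal to one near the support of $\chi$. As the norm on $W^{-1/2,2n}(\T^n)$ we take $\|q\|=\|\widetilde\chi q\|_{W^{-1/2,2n}(\R^n)}$. For test functions on $\R^n$ we set $b_q(u,w)=\langle q,u\overline w\rangle$. For smooth functions on $\T^n$, with normalized measure, we set $b_q(u,w)=(2\pi)^{-n}\langle q,\chi^2u\overline w\rangle$.

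\begin{Proposition}\label{form bound}
Let $q\in W^{-1/2,2n}(\T^n)$, and let $X=\R^n$ or $X=\T^n$. The form $b_q$ extends to $H^{1/2}(X)$, and for every $\varepsilon>0$ there is $C_\varepsilon$ such that
$$
|b_q(u,w)|\le\varepsilon\|u\|_{H^{1/2}(X)}\|w\|_{H^{1/2}(X)}+C_\varepsilon\|u\|_{L^2(X)}\|w\|_{L^2(X)}.
$$
\end{Proposition}
\begin{proof}
Let $X=\R^n$. By periodicity, duality and \eqref{product},
$$
|b_q(u,w)|\le C\|q\|\sum_\gamma\|\chi_\gamma u\|_{H^{1/2}}\|\chi_\gamma w\|_{H^{1/2}}\le C\|q\|\,\|u\|_{H^{1/2}}\|w\|_{H^{1/2}}.
$$
The last step uses $\sum_\gamma\|\chi_\gamma u\|_{H^t}^2\le C\|u\|_{H^t}^2$, which is clear for $t=0,1$ and follows for $t=1/2$ by interpolation. On the torus the same estimate holds with a single term in the sum.

Now write $q=q^\sharp+(q-q^\sharp)$, where $q^\sharp$ is a mollification of $q$ and $\|q-q^\sharp\|$ is small. Apply the estimate above to $q-q^\sharp$, and bound the form of $q^\sharp$ by means of $\|q^\sharp\|_{L^\infty}$.
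\end{proof}

Since $m\ge2$, the form $b_q$ has relative bound zero with respect to the form of $P(D)$. For real $q$ the sum is therefore closed and bounded below on $H^{m/2}(\R^n)$, and it defines the self-adjoint operator $\mathcal L_q$.

\section{Floquet decomposition and Thomas's criterion}\label{appendix b}
The Gelfand transform
$$
u\mapsto\sum_{\gamma\in2\pi\Z^n}e^{-ik\cdot(x+\gamma)}u(x+\gamma)
$$
is, up to a constant factor, unitary from $L^2(\R^n)$ onto $L^2([0,1)^n;L^2(\T^n))$. It maps $H^{m/2}(\R^n)$ onto $L^2([0,1)^n;H^{m/2}(\T^n))$. It also carries the form of $\mathcal L_q$ to the integral of the forms of $\mathcal L_q(k)$, as one checks on test functions. Thus $\mathcal L_q$ is unitarily equivalent to the direct integral over $[0,1)^n$ of the self-adjoint operators defined by $\mathcal L_q(k)$.

We use the following known result; see \cite{FS,GN} and \cite[Theorem~6.10]{Ku2}. Let $A(k)$, $k\in\R^n$, be self-adjoint operators whose resolvents $(A(k)+i)^{-1}$ are compact and real analytic in $k$. Then their direct integral over $[0,1)^n$ has no singular continuous spectrum. Moreover, each of its eigenvalues is an eigenvalue of $A(k)$ for a set of $k$ of positive measure.

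\begin{Proposition}\label{criterion}
Let $q\in W^{-1/2,2n}(\T^n)$ be real. Suppose that for every $\lambda\in\R$ there is $k\in\C^n$ such that $\mathcal L_{q-\lambda}(k)$ is injective. Then the spectrum of $\mathcal L_q$ is purely absolutely continuous.
\end{Proposition}
\begin{proof}
The operator $\mathcal L_{q-\lambda}(k)$ depends polynomially on $k$. By Proposition~\ref{form bound}, it differs by a compact operator from the isomorphism $p(D)+1:H^{m/2}(\T^n)\to H^{-m/2}(\T^n)$. Hence it is Fredholm of index zero. For real $k$ the associated self-adjoint operators have compact resolvents that are analytic in $k$. By the result above, it remains to exclude eigenvalues.

Fix $\lambda\in\R$. By hypothesis, $\mathcal L_{q-\lambda}(k)$ is invertible for one $k\in\C^n$. By the analytic Fredholm theorem, the set of $k$ at which it is not invertible is locally the zero set of a holomorphic function that does not vanish identically. Such a set meets $\R^n$ in a set of measure zero. Hence $\lambda$ is not an eigenvalue of $\mathcal L_q$.
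\end{proof}

\end{document}
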